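\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\swapnumbers
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{numba}[prop]{}
\newtheorem{rem}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\title{Regular Lie groups for Kac--Moody algebras of indefinite type\\ and for the monster Lie algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
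\begin{document}
\maketitle

\begin{abstract}
Let $\fk$ be the compact form of a symmetrizable Kac--Moody algebra. We complete $\fk$ by admitting infinite sums whose terms decrease rapidly, or exponentially, with the height. We show that both completions are Lie algebras of Lie groups which are regular in Milnor's sense. The first group is a Fr\'echet--Lie group. The second is modeled on a compactly regular (LB)-space of holomorphic germs. To our knowledge, such groups were previously available only in finite and affine type. The construction also applies to the monster Lie algebra, where it yields regular Lie groups on which the monster acts by automorphisms.
\end{abstract}

\tableofcontents

\section*{Introduction and statement of results}

Kac--Moody algebras of finite type belong to finite-dimensional Lie groups. Those of affine type belong, after completion, to extensions of loop groups \cite{GW84,PS}. In indefinite type, groups have been known since the 1980s as abstract groups and as ind-varieties \cite{KP85,Kumar}, but these constructions provide no charts. It is an old question whether a completion of such an algebra is the Lie algebra of a Lie group modeled on a locally convex space (see \cite{Suto,Leslie} for work in this direction, and \cite{Neeb} for the integrability problem in general). We answer it for the compact forms of all symmetrizable Kac--Moody algebras.

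\medskip\noindent
{\bf Definition.} A \emph{graded $*$-algebra} is a complex Lie algebra $\fa=\bigoplus_{j\in\Z}\fa_j$, graded by finite-dimensional subspaces, with an antilinear involution $*$ and a Hermitian inner product. We require that the $\fa_j$ are mutually orthogonal and that
\[
[x,y]^*=[y^*,x^*],\qquad \fa_j^*=\fa_{-j},\qquad \|x^*\|=\|x\|.
\]
Put $\jb j:=1+|j|$. We let $\fa^\infty$ be the space of formal sums $x=\sum_jx_j$ with $\sum_j\jb j^s\|x_j\|<\infty$ for all $s$. We let $\fa^\omega$ be the space of those with $\sum_je^{r|j|}\|x_j\|<\infty$ for some $r>0$.

\medskip
Given a graded $*$-algebra $\fg$, we write $\fk$, $\fk^\infty$ and $\fk^\omega$ for the sets of elements with $x^*=-x$ in $\fg$, $\fg^\infty$ and $\fg^\omega$. A symmetrizable Kac--Moody algebra is a graded $*$-algebra in a standard way. The grading is by height, $e_i^*=f_i$, and the inner product on the root spaces is the contravariant form, which is positive definite by a theorem of Kac and Peterson \cite{KP84}. The inner product on the Cartan subalgebra does not affect the completions. Then $\fk$ is the compact form.

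\paragraph{Theorem A} \emph{Let $\fg=\fg(A)$ be the Kac--Moody algebra of a symmetrizable generalized Cartan matrix $A$ of size $n$.
\begin{itemize}
\item[\rm(a)] There is a connected, $C^0$-regular Fr\'echet--Lie group $K^\infty$ with Lie algebra $\fk^\infty$.
\item[\rm(b)] There is a connected, $C^1$-regular Lie group $K^\omega$ with Lie algebra $\fk^\omega$, and a smooth injective homomorphism $K^\omega\to K^\infty$ which induces the inclusion of Lie algebras.
\end{itemize}}

\noindent
Regularity is recalled in \ref{regular}. It does not follow from completeness of the modeling space \cite{HS}. It makes the groups canonical up to coverings, because a simply connected regular Lie group is determined by its Lie algebra \cite{Milnor}.

\paragraph{Theorem B} \emph{The conclusions of Theorem~A also hold for the monster Lie algebra. The monster acts faithfully on both groups by Lie group automorphisms.}

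\bigskip\noindent
The next result connects $K^\infty$ with the algebraic theory. The dense subgroup in (a) is an image of the unitary form of Kac and Peterson \cite{KP85}, enlarged by the full torus. Part (c) applies, for instance, to the algebra known as $\fk(E_{10})$.

\paragraph{Theorem C} \emph{The groups in Theorem~A can be chosen with the following properties.
\begin{itemize}
\item[\rm(a)] The exponentials of $\fk\cap\fg_0$ and of the $n$ standard subalgebras $\mathfrak{su}(2)\subseteq\fk$ generate a dense subgroup of $K^\infty$.
\item[\rm(b)] There are weights $\Lambda_1,\dots,\Lambda_n$ with $\Lambda_i(\alpha_j^\vee)=\delta_{ij}$ such that each fundamental module $L(\Lambda_i)$ integrates to a strongly continuous unitary representation of $K^\infty$.
\item[\rm(c)] The intersection of $\fk$ with the split real form of $\fg$ has closures in $\fk^\infty$ and $\fk^\omega$ which are the Lie algebras of regular Lie subgroups of $K^\infty$ and $K^\omega$.
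\end{itemize}}

\noindent
These theorems rest on a general criterion. We say that a graded $*$-algebra $\fa$ has \emph{linear bounds} if there is $C\geq1$ such that
\begin{align}
\|[x,y]\|&\leq C\jb j\jb k\,\|x\|\,\|y\|,\label{A1}\\
|\langle[x,y],z\rangle-\langle y,[x^*,z]\rangle|&\leq C\jb j\,\|x\|\,\|y\|\,\|z\|\label{A2}
\end{align}
for all $x\in\fa_j$, $y\in\fa_k$ and $z\in\fa_{j+k}$. The Witt algebra is an example. Its completed compact forms consist of the smooth and the real analytic vector fields on the circle.

\paragraph{Theorem D} \emph{Let $\fa$ be a graded $*$-algebra with linear bounds and $\fg\subseteq\fa$ a $*$-stable graded subalgebra. Assume that $\fg_0$ is abelian, meets the center of $\fa$ trivially, and contains an element $d=d^*$ with $[d,x]=jx$ for all $j$ and all $x\in\fg_j$. Then conclusions {\rm(a)} and {\rm(b)} of Theorem~A hold, with groups of automorphisms of $\fa^\infty$.}

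\bigskip\noindent
The passage to compact forms cannot be avoided for these completions (Remark~\ref{nogo}). We do not treat non-symmetrizable matrices.

The closest earlier results known to us are the following. Kac and Peterson \cite{KP84} estimated the action of root vectors by means of the Casimir operator, and Section~\ref{sec-bounds} is a version of their argument. Suto \cite{Suto} exponentiated elements of completions of $\fk$ and obtained groups of operators. Leslie \cite{Leslie} constructed diffeological groups. For the monster Lie algebra, Carbone, Jurisich and Murray \cite{CJM} constructed a group of automorphisms of a formal completion, as an analog of a Lie group. Energy estimates like those of Section~\ref{sec-evol} are familiar from hyperbolic equations and from the representation theory of the Virasoro algebra \cite{GW85}. The new ingredient is a chart.

Our approach grew out of the construction of Lie groups of germs by Dahmen, Gl\"ockner and Schmeding \cite{DGS}. The map $x\mapsto\sum_jx_jz^j$ identifies $\fg^\omega$ with a space of germs of holomorphic Hilbert space-valued maps around the unit circle. As in \cite{DGS}, this space is compactly regular. Hence a compact family of germs lives on one complex neighborhood and can be estimated in one Banach space. In \cite{DGS} these Banach spaces are Lie algebras, and the Baker--Campbell--Hausdorff series supplies a chart. Here the bracket loses one degree, so that series is not available.

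Instead we adapt the second chart discussed in \cite{DGS}, the logarithmic derivative of Neeb and Wagemann \cite{NW}. Put $D:=\sqrt{-1}\,d$. For a loop $g$, the logarithmic derivative is $gD-D$ up to sign, and this expression makes sense for every automorphism $g$. Inverting $\ad D$ gains exactly the degree which the bracket loses. As a result, the orbit of $D$ is locally a graph of finite codimension, which can be found by solving an ordinary differential equation in $\fg_0$.

Section~\ref{sec-prel} collects tools, and Section~\ref{sec-bounds} establishes the linear bounds. Section~\ref{sec-evol} treats linear evolution equations, and Section~\ref{sec-chart} constructs the chart. The two parts of Theorem~D are proved in Sections~\ref{sec-smooth} and~\ref{sec-analytic}. Theorems A, B and C are deduced in Section~\ref{sec-appl}.

\section{Preliminaries and notation}\label{sec-prel}

Smooth maps and Lie groups are understood as in \cite{Milnor,Neeb,GN}. A \emph{Silva space} is the locally convex direct limit of an ascending sequence of Banach spaces with compact inclusion maps.

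\begin{numba}\label{facts}
We shall use four known facts.
\begin{itemize}
\item[(a)] Silva spaces are Hausdorff and complete, and finite products of Silva spaces are Silva spaces. Every bounded subset of a Silva space is relatively compact in one of the steps \cite{Floret}. In particular, Silva spaces are \emph{compactly regular}: each compact set is compact in some step.
\item[(b)] A map from an open subset of a Fr\'echet or Silva space to a complete locally convex space is smooth if it takes smooth curves to smooth curves (see \cite[\S3 and Theorem~4.11]{KM}).
\item[(c)] If $f\colon U\to F$ is smooth, so is $C([0,1],U)\to C([0,1],F)$, $c\mapsto f\circ c$ \cite{GN}.
\item[(d)] If $F$ is a compactly regular direct limit of Banach spaces $F_1\subseteq F_2\subseteq\cdots$, then $C([0,1],F)$ is the locally convex direct limit of the spaces $C([0,1],F_m)$ \cite{Mujica}.
\end{itemize}
\end{numba}

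\begin{numba}[Local description of Lie groups]\label{local}
Let $G$ be a group and $U\subseteq G$ a subset which carries a smooth manifold structure. Let $W=W^{-1}$ be an open subset of $U$ which contains $1$, generates $G$ and satisfies $WW\subseteq U$. Suppose that multiplication $W\times W\to U$ and inversion $W\to W$ are smooth. Then $G$ has a unique Lie group structure for which $W$ is an open submanifold (see \cite[Theorem~II.2.1]{Neeb}).
\end{numba}

\begin{numba}[Regularity]\label{regular}
Let $k\in\{0,1\}$. A Lie group $G$ is \emph{$C^k$-regular} if every $\eta\in C^k([0,1],L(G))$ is the right logarithmic derivative of a $C^1$-curve $g\colon[0,1]\to G$ with $g(0)=1$, and if $\eta\mapsto g(1)$ is smooth. Passing to inverses shows that left logarithmic derivatives give the same notion. Either property implies regularity in Milnor's sense.
\end{numba}

\begin{numba}[Norms]\label{norms}
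Let $\fa$ be a graded $*$-algebra. For $r\geq0$ and integers $s\geq0$, put $w(j):=e^{r|j|}\jb j^s$ and
\[
|x|_{r,s}:=\sum_jw(j)\|x_j\|,\qquad \|x\|_{r,s}^2:=\sum_jw(j)^2\|x_j\|^2 .
\]
Then $\|x\|_{r,s}\leq|x|_{r,s}\leq2\|x\|_{r,s+1}$. We abbreviate $|x|_s:=|x|_{0,s}$ and $\|x\|_s:=\|x\|_{0,s}$.

These norms make $\fa^\infty$ a Fr\'echet space in which bounded sets are relatively compact. The space $\fa^\omega$ is the Silva space whose steps are defined by the norms $|\cdot|_{r,0}$ with $r>0$. We write $Q_N$ for the projection onto $\bigoplus_{|j|\leq N}\fa_j$.

From $\jb{j+k}\leq\jb j\jb k$ and the mean value theorem we get
\begin{equation}\label{mean}
|\jb{j+k}^s-\jb k^s|\leq s\jb j^s\jb k^{s-1}.
\end{equation}
If $\fa$ has linear bounds, then
\begin{equation}\label{bracket}
|[x,y]|_{r,s}\leq C|x|_{r,s+1}|y|_{r,s+1}.
\end{equation}
A subset of $\fa^\infty$ is called \emph{$\omega$-bounded} if $|\cdot|_{r,0}$ is bounded on it for some $r>0$. Then $|\cdot|_{r',s}$ is bounded on it for all $r'<r$ and all $s$. By \ref{facts}\,(a), the $\omega$-bounded sets are exactly the bounded subsets of $\fa^\omega$. A set of curves is called $\omega$-bounded if the union of their images is.
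\end{numba}

The next lemma will reduce all questions about germs to a single estimate on a fixed complex neighborhood.

\begin{lem}\label{interpol}
\begin{itemize}
\item[\rm(a)] The spaces $\fa^\infty$ and $\fa^\omega$ induce the same topology on each $\omega$-bounded set.
\item[\rm(b)] If a smooth curve $c$ in $\fa^\infty$ is $\omega$-bounded on each compact interval, then $c$ is smooth as a curve in $\fa^\omega$.
\end{itemize}
\end{lem}

\begin{proof}
(a) This follows from $|x|_{r/2,0}^2\leq|x|_{r,0}|x|_0$.

(b) Fix a compact interval $I$ and $r>0$ such that $|c|_{r,0}$ is bounded on $I$. Let $M_{j,m}$ be the maximum of $\|c_j^{(m)}\|$ on $I$. The Landau--Kolmogorov inequality gives
\[
M_{j,m}^2\leq C_m\,M_{j,0}\,(M_{j,0}+M_{j,2m}),
\]
with $C_m$ independent of $j$. Here $M_{j,0}=O(e^{-r|j|})$, and $M_{j,2m}$ is bounded in $j$. Hence every derivative of $c$ is bounded on $I$ with respect to $|\cdot|_{r/3,0}$. By Taylor's formula, $c|_I$ is smooth for this norm.
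\end{proof}

\section{Bounds for the Lie bracket}\label{sec-bounds}

In this section, we verify \eqref{A1} and \eqref{A2} in a setting which covers all our examples.

\begin{numba}\label{setting}
Let $\fa=\fh\oplus\bigoplus_{\alpha\in\Delta}\fa^\alpha$ be the root space decomposition of a complex Lie algebra with respect to an abelian subalgebra $\fh$, with all summands finite-dimensional. Let $*$ be an antilinear involution with $[x,y]^*=[y^*,x^*]$ and $\fh^*=\fh$. Let $(\cdot|\cdot)$ be an invariant symmetric bilinear form with $(x^*|y^*)=\overline{(x|y)}$. We assume:
\begin{itemize}
\item[(K1)] The form is non-degenerate on $\fh$, the roots are real on $\fh_\R:=\{h\in\fh\colon h^*=h\}$, and $(x|x^*)>0$ for all non-zero root vectors $x$.
\item[(K2)] There is $d\in\fh_\R$ such that $\alpha\mapsto\alpha(d)$ maps $\Delta$ to $\Z\setminus\{0\}$ with finite fibers, and $\|\alpha\|=O(|\alpha(d)|)$ on $\Delta$.
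\item[(K3)] The subalgebra $\fn:=\bigoplus_{\alpha(d)>0}\fa^\alpha$ is generated by root vectors $e_i\in\fa^{\alpha_i}$ which are orthogonal to $[\fn,\fn]$ for the form $H(x,y):=(x|y^*)$. There is a linear form $\rho$ on $\fh$ with $2(\rho|\alpha_i)=(\alpha_i|\alpha_i)$ for all $i$.
\end{itemize}
We grade $\fa$ by the eigenvalues of $\ad d$. As inner product we take $H$ on the root spaces, and the complexification of any Euclidean product on $\fh_\R$. This makes $\fa$ a graded $*$-algebra. Invariance of the form gives
\begin{equation}\label{contra}
H([a,x],y)=H(x,[a^*,y]),\qquad H(x,y)=H(y^*,x^*).
\end{equation}
\end{numba}

Let $\mu\colon\fn\otimes\fn\to\fn$ be the bracket. Let $\mu^\dagger$ be its adjoint, formed in each finite-dimensional weight space. For Kac--Moody algebras the following identity is due to Kac and Peterson (see \cite[Lemma~11.6]{Kac}). We include a proof which also covers the monster Lie algebra.

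\begin{lem}\label{casimir}
On $\fa^\alpha\subseteq\fn$, the operator $\mu\mu^\dagger$ is multiplication by $c(\alpha):=2(\rho|\alpha)-(\alpha|\alpha)$.
\end{lem}

\begin{proof}
Let $u\in\fa^\alpha$ and $v\in\fa^\beta$ lie in $\fn$, and let $x,y\in\fn$. By \eqref{contra} and the Jacobi identity,
\[
\langle[u,v],[x,y]\rangle=T(u,v)-T(v,u),
\]
where
\[
T(u,v):=H([[x^*,u],v],y)=H([x^*,u],[y,v^*]).
\]
Split $[x^*,u]$ into its parts of positive, zero and negative degree, and write $z_+$ for the positive part of an element $z$. The adjoint of $\ad v$ on $\fn$ is $y\mapsto[v^*,y]_+$. By \eqref{contra}, the positive and the negative part contribute to $T(u,v)$ the terms
\begin{align*}
\langle u,[x,[y,v^*]_+]\rangle&=-\langle(1\otimes\ad v)\mu^\dagger u,\,x\otimes y\rangle,\\
\langle v,[[u^*,x]_+,y]\rangle&=\langle(\ad u\otimes1)\mu^\dagger v,\,x\otimes y\rangle .
\end{align*}
The part of degree zero is $-\langle u,x\rangle h_\alpha$, where $(h_\alpha|\cdot)=\alpha$ on $\fh$. It contributes $-(\alpha|\beta)\langle u,x\rangle\langle v,y\rangle$. Writing a dot for the action of $\fn$ on $\fn\otimes\fn$, we obtain
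\[
\mu^\dagger[u,v]=u.\mu^\dagger v-v.\mu^\dagger u-(\alpha|\beta)(u\otimes v-v\otimes u).
\]
Applying $\mu$ yields
\[
\mu\mu^\dagger[u,v]=[u,\mu\mu^\dagger v]+[\mu\mu^\dagger u,v]-2(\alpha|\beta)[u,v].
\]
We have $c(\alpha+\beta)=c(\alpha)+c(\beta)-2(\alpha|\beta)$. Moreover $\mu^\dagger e_i=0$ and $c(\alpha_i)=0$ by (K3). The assertion follows by induction on the length of iterated brackets of the $e_i$.
\end{proof}

\begin{prop}\label{bounds}
In the setting of {\rm\ref{setting}}, $\fa$ has linear bounds.
\end{prop}

\begin{proof}
Let $x\in\fa_j$ and $y\in\fa_k$. We claim that
\begin{equation}\label{sharp}
\|[x,y]\|\leq C'(\jb j+\jb k)\|x\|\,\|y\|
\end{equation}
for some constant $C'$.

If $j,k>0$, this follows from Lemma~\ref{casimir}, since $c(\alpha)=O(\alpha(d)^2)$ by (K2). If $j=0$, it follows directly from (K2). In general, consider the alternating trilinear form $([x,y]|z)$ with $z\in\fa_{-j-k}$. Either one of the three degrees is zero, or two of them have the same sign. After permuting the arguments, and applying $*$ if necessary, we are in one of the two cases already treated. Hence
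\[
|([x,y]|z)|\leq C''(\jb j+\jb k)\|x\|\,\|y\|\,\|z\|.
\]
The form $(\cdot|\cdot)$ identifies $\fa_m$ with the dual of $\fa_{-m}$, isometrically for $m\neq0$. This proves \eqref{sharp}, and hence \eqref{A1}.

By \eqref{contra}, the left-hand side of \eqref{A2} vanishes unless $k=0$ or $j+k=0$. In these cases $|k|$ and $|j+k|$ are at most $|j|$, so \eqref{sharp} bounds both terms.
\end{proof}

\section{Linear evolution equations}\label{sec-evol}

From here to the end of Section~\ref{sec-analytic}, let $\fg\subseteq\fa$ be as in Theorem~D. We put
\[
V:=\fa^\infty,\qquad E:=\fk^\infty,\qquad \cP:=C([0,1],E).
\]

\begin{lem}[Energy estimates]\label{energy}
Let $x\in E$ and $y\in\fa$. For the inner products belonging to the norms $\|\cdot\|_{r,s}$, we have
\begin{align}
\re\langle[x,y],y\rangle_{0,s}&\leq C(s+1)|x|_{s+1}\|y\|_s^2,\label{en1}\\
\re\langle[x,y],y\rangle_{r,0}&\leq C|x|_{r,3}\Big((1+r)\|y\|_{r,0}^2+r\sum_k|k|e^{2r|k|}\|y_k\|^2\Big).\label{en2}
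\end{align}
By continuity, \eqref{en1} holds for all $y\in V$.
\end{lem}

\begin{proof}
Let $w$ be the weight in question and $u_k:=w(k)y_k$. The left-hand side equals
\[
\re\langle[x,u],u\rangle+\re\sum_{j,k}\Big(\frac{w(j+k)}{w(k)}-1\Big)\langle[x_j,u_k],u_{j+k}\rangle .
\]
Since $x^*=-x$, twice the first term is $\langle[x,u],u\rangle-\langle u,[x^*,u]\rangle$. By \eqref{A2} and the Cauchy--Schwarz inequality, this is at most $C|x|_1\|u\|^2$. By \eqref{A1}, the second term is at most
\[
C\sum_{j,k}\jb j\jb k\Big|\frac{w(j+k)}{w(k)}-1\Big|\,\|x_j\|\,\|u_k\|\,\|u_{j+k}\|.
\]
For $w(k)=\jb k^s$, this is at most $Cs|x|_{s+1}\|u\|^2$, by \eqref{mean}.

For $w(k)=e^{r|k|}$, the absolute value is at most $r|j|e^{r|j|}$. We also have $\jb k^2\leq\jb j\jb k\jb{j+k}$. So the sum is at most $Cr|x|_{r,3}\sum_k\jb k\|u_k\|^2$.
\end{proof}

\begin{prop}\label{evolution}
\begin{itemize}
\item[\rm(a)] For $\eta\in\cP$, $f\in C([0,1],V)$ and $v\in V$, the problem
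\[
y'=[\eta,y]+f,\qquad y(0)=v
\]
has a unique $C^1$-solution. The map $(\eta,f,v)\mapsto y\in C([0,1],V)$ is smooth. If $v$ and the values of $f$ lie in $E$, so do the values of $y$.
\item[\rm(b)] For $f=0$, the map $U_\eta(t)\colon v\mapsto y(t)$ is an automorphism of the topological Lie algebra $V$ which takes $E$ onto $E$.
\item[\rm(c)] Put $\ve(\eta):=U_\eta(1)$. There is a smooth map $\vartheta\colon\cP\times\cP\to E$ such that
\[
\tfrac{d}{dp}\big|_{p=0}\,\ve(\eta+p\beta)v=[\vartheta(\eta,\beta),\ve(\eta)v],\qquad \vartheta(0,\beta)=\int_0^1\beta(t)\,dt .
\]
\item[\rm(d)] If $\eta$ and $v$ range through $\omega$-bounded sets, so do the curves $t\mapsto U_\eta(t)v$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Uniqueness follows from \eqref{en1} and Gronwall's lemma. For existence, solve the finite-dimensional problem
\begin{equation}\label{galerkin}
y_N'=Q_N([\eta,y_N]+f),\qquad y_N(0)=Q_Nv
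\end{equation}
in $Q_N\fa$. The projection $Q_N$ is orthogonal for all our inner products. So \eqref{en1} and Gronwall's lemma bound each $\|y_N(t)\|_s$ uniformly in $N$ and $t$. By \eqref{bracket}, the derivatives $y_N'$ are bounded in $V$ too. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C([0,1],V)$. The limit solves the integrated equation. If the data lie in $E$, so does each $y_N$.

Now let the data depend smoothly on $p\in\R$. Then $\partial_p^my_N$ solves an equation of the form \eqref{galerkin}, with $f$ replaced by
\[
\partial_p^mf+\sum_{l=1}^m\binom ml[\partial_p^l\eta,\partial_p^{m-l}y_N].
\]
By induction on $m$, all $\partial_p^my_N$ and $\partial_t\partial_p^my_N$ are bounded in $V$, uniformly in $N$ and $t$ and locally uniformly in $p$. Hence a subsequence converges in $C^\infty(\R,C([0,1],V))$. Thus $y$ depends smoothly on $p$, and \ref{facts}\,(b) applies.

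(b) The bracket of two solutions is a solution, by the Jacobi identity. The inverse of $U_\eta(t)$ is obtained by reversing time.

(c) Let $\zeta'=[\eta,\zeta]+\beta$ with $\zeta(0)=0$, and put $\vartheta(\eta,\beta):=\zeta(1)$. Let $y:=U_\eta(\cdot)v$. Both $\frac{d}{dp}|_{p=0}U_{\eta+p\beta}(\cdot)v$ and $[\zeta,y]$ solve $z'=[\eta,z]+[\beta,y]$ with $z(0)=0$. So they coincide.

(d) Choose $r>0$ and $R$ such that $|\eta(t)|_{r,3}\leq R$ and $\|v\|_{r,0}\leq R$ throughout. Put $r(t):=re^{-CRt}$, and let $y_N$ solve \eqref{galerkin} with $f=0$. When we differentiate $\|y_N(t)\|^2_{r(t),0}$, the term coming from $r'(t)=-CR\,r(t)$ absorbs the last term in \eqref{en2}. Thus
\[
\tfrac{d}{dt}\|y_N(t)\|^2_{r(t),0}\leq2CR(1+r)\|y_N(t)\|^2_{r(t),0}.
\]
Letting $N\to\infty$, we obtain $\|U_\eta(t)v\|_{r(1),0}\leq Re^{CR(1+r)}$.
\end{proof}

\begin{numba}[Operations on paths]\label{paths}
Fix a smooth non-decreasing map $\chi$ of $[0,1]$ onto itself with $\chi'(0)=\chi'(1)=0$. For $\eta,\eta_1,\eta_2\in\cP$, put $\check\eta(t):=-\eta(1-t)$ and
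\[
(\eta_1\star\eta_2)(t):=\begin{cases}2\chi'(2t)\,\eta_2(\chi(2t))&\text{if }t\leq\frac12,\\ 2\chi'(2t-1)\,\eta_1(\chi(2t-1))&\text{if }t\geq\frac12.\end{cases}
\]
The \emph{$N$-pieces} of $\eta$ are the curves $\eta^l(t):=\frac1N\eta(\frac{l+t}N)$ for $0\leq l<N$. All these operations are continuous and linear. By uniqueness of solutions,
\[
\ve(\eta_1\star\eta_2)=\ve(\eta_1)\ve(\eta_2),\qquad \ve(\check\eta)=\ve(\eta)^{-1},\qquad U_\eta(\tfrac{l+t}N)=U_{\eta^l}(t)\,U_\eta(\tfrac lN).
\]
In particular,
\[
K^\infty:=\ve(\cP)
\]
is a group of automorphisms of $V$. As $N\to\infty$, the $N$-pieces tend to $0$, uniformly for $\eta$ in a bounded set.
\end{numba}

\section{A chart from the orbit of the grading element}\label{sec-chart}

Write $E=\ft\oplus\fp$, where $\ft:=E\cap\fg_0$ and $\fp:=\{x\in E\colon x_0=0\}$. Let $\pi_0$ and $\pi$ be the projections onto $\ft$ and $\fp$. The element $D=\sqrt{-1}\,d$ lies in $\ft$, and its centralizer in $E$ is $\ft$. Since $\ft$ meets the center of $\fa$ trivially, $E$ acts faithfully on $V$.

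Put $\delta:=\frac1{8C}$ and $B:=\{Z\in E\colon|Z-D|_1<\delta\}$. For $Z\in B$, consider the linear map
\[
L_Z\colon\fp\to\fp,\qquad L_Zx:=\pi[x,Z].
\]

\begin{lem}\label{invert}
Each $L_Z$ is bijective. The map $\lambda\colon B\times\fp\to\fp$, $\lambda(Z,Y):=L_Z^{-1}Y$, is smooth and satisfies $|\lambda(Z,Y)|_1\leq4|Y|_0$. It takes $\omega$-bounded sets to $\omega$-bounded sets.
\end{lem}

\begin{proof}
Write $Z=D+W$. For $x\in\fp$ we have $(L_Dx)_j=-\sqrt{-1}\,jx_j$, whence $|x|_{r,s+1}\leq2|L_Dx|_{r,s}$. By \eqref{A1} and \eqref{mean},
\[
|[x,W]|_s\leq C|W|_1|x|_{s+1}+Cs|W|_{s+1}|x|_s .
\]
The coefficient $C|W|_1$ does not depend on $s$ and is less than $\frac14$. Hence
\begin{equation}\label{elliptic}
|x|_{s+1}\leq4|L_Zx|_s+4Cs|W|_{s+1}|x|_s .
\end{equation}
Taking $s=0$, we see that $L_Z$ is injective and that the stated bound holds.

For $x\in Q_N\fp$, the same estimate holds with $Q_NL_Z$ in place of $L_Z$. So $Q_NL_Z$ is injective on the finite-dimensional space $Q_N\fp$, and there is a unique $x_N\in Q_N\fp$ with $Q_NL_Zx_N=Q_NY$. By \eqref{elliptic} and induction on $s$, the sequence $(x_N)$ is bounded in $\fp$. Any cluster point $x$ satisfies $L_Zx=Y$.

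If $Z$ and $Y$ depend smoothly on $p\in\R$, then
\[
Q_NL_Z\,\partial_p^mx_N=Q_N\Big(\partial_p^mY-\sum_{l=1}^m\binom ml\pi[\partial_p^{m-l}x_N,\partial_p^lZ]\Big).
\]
By induction, all derivatives are bounded uniformly in $N$ and locally uniformly in $p$. Smoothness of $\lambda$ follows as in Proposition~\ref{evolution}.

Finally, let $(Z,Y)$ range through an $\omega$-bounded set. Since $|W|_{r,1}\leq|W|_1+r|W|_{r,2}$, there is $r>0$ such that $C|W|_{r,1}\leq\frac14$ and $|Y|_{r,0}$ is bounded throughout. By \eqref{bracket},
\[
|x_N|_{r,1}\leq2|Y|_{r,0}+\tfrac12|x_N|_{r,1}.
\]
Hence $|\lambda(Z,Y)|_{r,1}\leq4|Y|_{r,0}$.
\end{proof}

Define a smooth map $F\colon B\times\fp\to\ft$ by $F(Z,Y):=\pi_0[\lambda(Z,Y),Z]$. As $\pi_0[\fp,D]=0$, we have
\begin{equation}\label{F}
[\lambda(Z,Y),Z]=Y+F(Z,Y),\qquad \|F(Z,Y)\|\leq4C\delta|Y|_0=\tfrac12|Y|_0 .
\end{equation}

\begin{lem}\label{tangent}
Let $g\in K^\infty$, and suppose that $Z:=gD$ lies in $B$. Then every $Y\in[E,Z]$ satisfies $\pi_0Y=F(Z,\pi Y)$.
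\end{lem}

\begin{proof}
The space $g\ft$ centralizes $Z$. It meets $\fp$ trivially because $L_Z$ is injective. Its dimension is the codimension of $\fp$, so $E=\fp\oplus g\ft$. Therefore $Y=[x,Z]$ for some $x\in\fp$, and then $x=\lambda(Z,\pi Y)$.
\end{proof}

\begin{numba}[The parametrization]\label{param}
Let $\Omega_0:=\{X\in\fp\colon|X|_1<\delta/2\}$. For $X\in\Omega_0$, consider the differential equation
\[
a'(t)=F(D+tX+a(t),X),\qquad a(0)=0
\]
in the finite-dimensional space $\ft$. By \eqref{F}, the solution satisfies $|tX+a(t)|_1\leq\frac32|X|_1<\delta$ as long as it exists and $t\leq1$. So it exists on $[0,1]$. Put
\[
Z_X(t):=D+tX+a(t),\qquad \xi_X(t):=\lambda(Z_X(t),X),\qquad \sigma(X):=\ve(\xi_X).
\]
The map $\Omega_0\to\cP$, $X\mapsto\xi_X$, is smooth, by smooth dependence on parameters and \ref{facts}\,(b). By \eqref{F}, we have $Z_X'=[\xi_X,Z_X]$ and $Z_X(0)=D$. Hence $\sigma(X)D=Z_X(1)$, and therefore
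\begin{equation}\label{section}
\sigma(X)D\in B,\qquad \pi(\sigma(X)D)=X .
\end{equation}
The vectors $\sigma(X)v$ and $\sigma(X)^{-1}v=\ve(\check\xi_X)v$ depend smoothly on $(X,v)$. By Proposition~\ref{evolution}\,(c), there is a smooth map $\theta\colon\Omega_0\times\fp\to E$ such that
\begin{equation}\label{theta}
\tfrac{d}{dt}\sigma(X(t))v=[\theta(X(t),X'(t)),\sigma(X(t))v]
\end{equation}
for each $C^1$-curve $X(\cdot)$ in $\Omega_0$. Since $\xi_{pY}(t)=p\,\lambda(Z_{pY}(t),Y)$ and $Z_0\equiv D$, we may take $\theta(0,Y)=L_D^{-1}Y$.

Regard $h\in\ft$ as a constant path. Then $\ve(h)$ acts on each $\fa_j$ as $e^{\ad h}$, and it fixes $D$. For $X\in\Omega_0$ and $h\in\ft$, we set
\[
\gamma(X+h):=\xi_X\star h,\qquad \Psi(X+h):=\ve(\gamma(X+h))=\sigma(X)e^{\ad h}.
\]
The map $\gamma$ is smooth and $\gamma(0)=0$. By Lemma~\ref{invert}, $\gamma$ takes $\omega$-bounded sets to $\omega$-bounded sets.
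\end{numba}

The main point is that short evolutions never leave the image of $\Psi$. Let
\[
\cU:=\{\eta\in\cP\colon|U_\eta(t)D-D|_1<\delta/2\text{ for all }t\}.
\]
This is an open $0$-neighborhood in $\cP$.

\begin{prop}\label{lift}
There is a smooth map $\cU\to C([0,1],\Omega_0+\ft)$, $\eta\mapsto\ell_\eta$, with $\ell_0=0$, such that each $\ell_\eta$ is a $C^1$-curve and
\[
U_\eta(t)=\Psi(\ell_\eta(t)),\qquad \pi\ell_\eta(t)=\pi(U_\eta(t)D)\qquad\text{for all }t.
\]
\end{prop}

\begin{proof}
Put $Z(t):=U_\eta(t)D$ and $X(t):=\pi Z(t)$. Then $X$ is a $C^1$-curve in $\Omega_0$ with $X'=\pi[\eta,Z]$. Put also $\widetilde Z(t):=\sigma(X(t))D$.

By \eqref{section}, both $Z$ and $\widetilde Z$ are curves in $B$ which start at $D$ and have $\fp$-component $X$. We have $Z'\in[E,Z]$, and $\widetilde Z'\in[E,\widetilde Z]$ by \eqref{theta}. By Lemma~\ref{tangent}, the $\ft$-components of both curves solve
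\[
b'(t)=F(b(t)+X(t),X'(t)),\qquad b(0)=D .
\]
This is a differential equation in $\ft$ whose right-hand side is locally Lipschitz in $b$. Hence $Z=\widetilde Z$.

Consequently, $k(t):=\sigma(X(t))^{-1}U_\eta(t)$ fixes $D$. Differentiating $\sigma(X(t))k(t)v=U_\eta(t)v$ and using \eqref{theta}, we find
\[
\tfrac d{dt}k(t)v=[\zeta(t),k(t)v],\qquad \zeta(t):=\sigma(X(t))^{-1}\big(\eta(t)-\theta(X(t),X'(t))\big)\in E .
\]
Taking $v=D$ gives $[\zeta(t),D]=0$, so $\zeta(t)\in\ft$. Since $\ft$ is abelian, $k(t)=e^{\ad h(t)}$ with $h(t):=\int_0^t\zeta$.

We set $\ell_\eta:=X+h$. By Proposition~\ref{evolution}\,(a) and \ref{facts}\,(c), the continuous curves $Z$, $X$, $X'$, $\zeta$ and $h$ depend smoothly on $\eta$.
\end{proof}

\section{Construction of a regular Lie group structure on $K^\infty$}\label{sec-smooth}

For large $N_0$, the homomorphism $h\mapsto e^{\ad h}|_{Q_{N_0}\fa}$ on $\ft$ has injective differential. Choose an open ball $\ft_0\subseteq\ft$ around $0$ on whose closure it is injective, and put $\Omega:=\Omega_0+\ft_0$. By \eqref{section}, the element $\Psi(X+h)$ determines $X$. Hence $\Psi$ is injective on $\Omega$.

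\begin{proof}[Proof of Theorem D\,{\rm(a)}]
\emph{Step 1: The manifold structure.} Put $\kappa(\eta):=\ell_\eta(1)$, so that $\ve=\Psi\circ\kappa$ on $\cU$. The maps
\begin{equation}\label{operations}
m(u,v):=\kappa(\gamma(u)\star\gamma(v)),\qquad \iota(u):=\kappa\big(\gamma(u)\check{\ }\,\big)
\end{equation}
are defined and smooth near the origin, and they vanish there. Choose an open $0$-neighborhood $O\subseteq\Omega$ such that $m$ maps $O\times O$ to $\Omega$ and $\iota$ maps $O$ to $\Omega$. By \ref{paths},
\[
\Psi(m(u,v))=\Psi(u)\Psi(v),\qquad \Psi(\iota(u))=\Psi(u)^{-1}.
\]
The set $O_1:=\{u\in O\colon\iota(u)\in O\}$ is an open $0$-neighborhood. It is stable under $\iota$ because $\Psi|_\Omega$ is injective. Let
\[
\cU_1:=\{\eta\in\cU\colon\ell_\eta([0,1])\subseteq O_1\},
\]
which is an open $0$-neighborhood in $\cP$. For large $N$, the $N$-pieces of a given $\eta\in\cP$ lie in $\cU_1$. So $\Psi(O_1)$ generates $K^\infty$. By \ref{local}, $K^\infty$ is a Lie group for which $\Psi|_{O_1}$ is a diffeomorphism onto an open set.

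\emph{Step 2: The Lie algebra.} The map $(u,v)\mapsto\Psi(u)v$ is smooth, so $K^\infty$ acts smoothly on $V$. Its derived representation is a homomorphism of Lie algebras. In our chart, by \ref{param}, it is given by $u\mapsto\ad\Theta(u)$, where
\[
\Theta(X+h):=L_D^{-1}X+h .
\]
The map $\Theta$ is an automorphism of the locally convex space $E$, and $E$ acts faithfully on $V$. Hence $\Theta$ is an isomorphism of topological Lie algebras $L(K^\infty)\to E$. We use it as an identification.

\emph{Step 3: Regularity.} If $g$ is a $C^1$-curve in $K^\infty$ with right logarithmic derivative $\beta$, then $\frac d{dt}g(t)v=[\beta(t),g(t)v]$ for all $v\in V$. For $\eta\in\cU_1$, the curve $U_\eta=\Psi\circ\ell_\eta$ is $C^1$. By faithfulness, its right logarithmic derivative is $\eta$. Moreover, $\ve=\Psi\circ\kappa$ is smooth on $\cU_1$.

For arbitrary $\eta\in\cP$, choose $N$ such that the $N$-pieces lie in $\cU_1$. This remains true on a neighborhood of $\eta$. By \ref{paths}, $U_\eta$ is $C^1$ on each of the $N$ subintervals, with logarithmic derivative $\eta$. As $\eta$ is continuous, $U_\eta$ is $C^1$ on $[0,1]$. Finally, $\ve(\eta)=\ve(\eta^{N-1})\cdots\ve(\eta^0)$ depends smoothly on $\eta$. Thus $K^\infty$ is $C^0$-regular. It is connected because the curves $U_\eta$ reach all of its points.
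\end{proof}

\section{Construction of a regular Lie group structure on $K^\omega$}\label{sec-analytic}

Put $E^\omega:=\fk^\omega$ and $\cP^\omega:=C([0,1],E^\omega)$. By compact regularity and Lemma~\ref{interpol}\,(a), $\cP^\omega$ consists precisely of the $\omega$-bounded curves in $\cP$. It is stable under the operations of \ref{paths}. Hence
\[
K^\omega:=\ve(\cP^\omega)
\]
is a subgroup of $K^\infty$.

\begin{proof}[Proof of Theorem D\,{\rm(b)}]
\emph{Step 1: The manifold structure.} We know from \ref{param} that $\gamma$ preserves $\omega$-boundedness. The same holds for $\kappa$ on $\kappa^{-1}(\Omega)$. Indeed, its $\fp$-component is $\pi(\ve(\eta)D)$, to which Proposition~\ref{evolution}\,(d) applies, and its $\ft$-component lies in $\ft_0$. Hence the maps $m$ and $\iota$ from \eqref{operations} preserve $\omega$-boundedness.

A smooth curve in $E^\omega$ is smooth in $E$, and it is $\omega$-bounded on compact intervals. By Lemma~\ref{interpol}\,(b), $m$ and $\iota$ therefore take smooth curves in $E^\omega\times E^\omega$, resp.\ $E^\omega$, to smooth curves in $E^\omega$. By \ref{facts}\,(b), they restrict to smooth maps
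\[
(O\cap E^\omega)^2\to\Omega\cap E^\omega,\qquad O\cap E^\omega\to\Omega\cap E^\omega .
\]
We have $\Psi(\Omega\cap E^\omega)\subseteq K^\omega$. Passing to $N$-pieces, we see that $\Psi(O_1\cap E^\omega)$ generates $K^\omega$. By \ref{local}, $K^\omega$ is a Lie group modeled on $E^\omega$.

In our charts, the inclusion $K^\omega\to K^\infty$ is the inclusion $E^\omega\to E$, so it is smooth. Since $\Theta$ restricts to an automorphism of the locally convex space $E^\omega$, it identifies $L(K^\omega)$ with the Lie algebra $E^\omega$.

\emph{Step 2: Existence of evolutions.} Let $\eta\in\cU_1\cap\cP^\omega$. In the notation of the proof of Proposition~\ref{lift}, we have $\ell_\eta'=\pi[\eta,Z]+\zeta$. This curve is continuous in $E$ and $\omega$-bounded, hence continuous in $E^\omega$. So $U_\eta$ is a $C^1$-curve in $K^\omega$. Its logarithmic derivative is $\eta$, because this holds in $K^\infty$. Passing to $N$-pieces gives the same conclusion for every $\eta\in\cP^\omega$. In particular, $K^\omega$ is connected.

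\emph{Step 3: Smoothness of the evolution map.} We factor through an auxiliary Silva space, following an idea of Gl\"ockner \cite{Gl}. For $q\geq2$, let $E_q$ be the step of $E^\omega$ with norm $|\cdot|_{1/q,0}$. Let $S_q$ be the Banach space of H\"older continuous curves $[0,1]\to E_q$ of exponent $1/q$. The inclusions $S_q\to S_{q+1}$ are compact, by the Arzel\`a--Ascoli theorem and interpolation of H\"older norms. So $S:=\bigcup_qS_q$ is a Silva space.

The inclusion $S\to\cP$ is continuous, and bounded subsets of $S$ are $\omega$-bounded. As in Step~1, it follows that $\kappa\colon\cU_1\cap S\to E^\omega$ is smooth.

By \ref{facts}\,(d), the space $C^1([0,1],E^\omega)\cong E^\omega\times\cP^\omega$ is the locally convex direct limit of the spaces $C^1([0,1],E_q)$. Hence it is continuously included in $S$. Therefore $\ve=\Psi\circ\kappa$ is a smooth $K^\omega$-valued map on $\cU_1\cap C^1([0,1],E^\omega)$. Passing to $N$-pieces once more, we see that $\ve$ is smooth on all of $C^1([0,1],E^\omega)$.
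\end{proof}

\begin{rem}\label{nogo}
If $\fg$ is infinite-dimensional, then neither $\fg^\infty$ nor $\fg^\omega$ is the Lie algebra of a Lie group with an exponential function. In such a group, $\mathrm{Ad}(\exp td)$ would multiply the $j$-th component of every element by $e^{tj}$. For $t=1$, this takes an element with $\|y_j\|=e^{-|j|}$ for infinitely many $j>0$ out of $\fg^\infty$. The same argument applies to the split real form of a Kac--Moody algebra.
\end{rem}

\section{Kac--Moody algebras and the monster Lie algebra}\label{sec-appl}

We need two more properties of the groups from Theorem~D.

\begin{lem}[Symmetries]\label{symmetry}
Let $\varphi$ be a real linear, isometric automorphism of $\fa$ which preserves the grading and $\fg$ and commutes with $*$. Assume that $\varphi D=cD$ with $c=\pm1$. Then conjugation by $\varphi$ preserves $K^\infty$ and $K^\omega$, and
\[
\varphi\Psi(X+h)\varphi^{-1}=\Psi(c\varphi X+\varphi h).
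\]
Hence $\varphi$ induces Lie group automorphisms, with differential $\varphi$. Their fixed points form regular Lie subgroups whose Lie algebras are the fixed points of $\varphi$ in $E$ and in $E^\omega$.
\end{lem}

\begin{proof}
We have $\varphi\ve(\eta)\varphi^{-1}=\ve(\varphi\eta)$. The map $c\varphi$ fixes $D$ and preserves $B$. It satisfies
\[
\lambda(c\varphi Z,c\varphi Y)=\varphi\lambda(Z,Y),\qquad F(c\varphi Z,c\varphi Y)=c\varphi F(Z,Y).
\]
Thus $\xi_{c\varphi X}=\varphi\xi_X$, which gives the formula. Also $\Theta(c\varphi X+\varphi h)=\varphi\Theta(X+h)$.

So the automorphisms are linear in our charts, and their fixed points correspond to closed subspaces. The evolution of a $\varphi$-fixed curve consists of fixed points. Hence the subgroups inherit regularity.
\end{proof}

\begin{lem}\label{weak}
Let $(\eta_\nu)$ be a bounded sequence in $\cP$, and let $\eta\in\cP$. If $\int_0^t\eta_\nu\to\int_0^t\eta$ for each $t$, then $\ve(\eta_\nu)\to\ve(\eta)$ in $K^\infty$.
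\end{lem}

\begin{proof}
After passing to $N$-pieces, we may assume that all curves lie in $\cU_1$. Let $v\in V$ and $y_\nu:=U_{\eta_\nu}(\cdot)v$. By \eqref{en1} and \eqref{bracket}, the curves $y_\nu$ and $y_\nu'$ are uniformly bounded. Let $y$ be the uniform limit of a subsequence. Approximating $y$ by step functions, we see that $\int_0^t[\eta_\nu,y_\nu]\to\int_0^t[\eta,y]$ along this subsequence. So $y=U_\eta(\cdot)v$, and hence $\ve(\eta_\nu)v\to\ve(\eta)v$.

Write $\kappa(\eta_\nu)=X_\nu+h_\nu$ and $\kappa(\eta)=X+h$. Taking $v=D$ gives $X_\nu\to X$. Then
\[
e^{\ad h_\nu}v=\sigma(X_\nu)^{-1}\ve(\eta_\nu)v\to e^{\ad h}v
\]
for all $v$. By the choice of $\ft_0$, this implies $h_\nu\to h$.
\end{proof}

\begin{proof}[Proof of Theorem A]
To accommodate the center of $\fg$, we enlarge $A$ to
\[
\widehat A:=\begin{pmatrix}A&-I\\-I&2I\end{pmatrix}.
\]
This is a generalized Cartan matrix. It is symmetrized by using the symmetrizing factors of $A$ twice. Its determinant is $\det(2A-I)$, an odd integer. So $\fa:=\fg(\widehat A)$ has trivial center \cite[Proposition~1.6]{Kac}.

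The algebra $\fa$ satisfies (K1) by \cite[Theorems 2.2 and 11.7]{Kac}. It satisfies (K2) and (K3) with the height grading and the Chevalley generators. By Proposition~\ref{bounds}, $\fa$ has linear bounds.

Choose a $*$-stable subspace $\fh$ of the Cartan subalgebra of $\fa$, of dimension $2n-\operatorname{rank}A$, which contains $\alpha_1^\vee,\dots,\alpha_n^\vee$ and on which $\alpha_1,\dots,\alpha_n$ are linearly independent. This is a realization of $A$. By the presentation of $\fg$ in \cite[Theorem~9.11]{Kac}, there is a homomorphism $\fg\to\fa$ which is the identity on $\fh$ and on $e_i,f_i$ for $i\leq n$. It is injective, since no non-zero ideal of $\fg$ meets $\fh$ trivially.

This embedding respects heights and $*$. It is isometric on the root spaces, because an invariant form is determined there by the numbers $(e_i|f_i)$. Finally, $\fg_0=\fh$ contains an element $d=d^*$ with $\alpha_i(d)=1$ for $i\leq n$. So Theorem~D applies.
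\end{proof}

\begin{proof}[Proof of Theorem B]
We use the following properties of the complexified monster Lie algebra $\fm$, due to Borcherds \cite[\S\S6--7]{Bor}.
\begin{itemize}
\item It has a two-dimensional Cartan subalgebra $\fh$ and finite-dimensional root spaces. Its roots are $\pm(1,-1)$ and the pairs $(m,n)\in\Z^2$ with $mn>0$.
\item It has a non-degenerate invariant form, for which $(m,n)$ has norm $-2mn$. It has a Cartan involution whose contravariant form is positive definite on the root spaces.
\item The sum $\fn$ of the root spaces with $m>0$ is generated by those with $m=1$.
\item The monster acts faithfully on $\fm$. It preserves all these structures and fixes $\fh$ pointwise.
\end{itemize}
Let $*$ be the antilinear extension of the negative of the Cartan involution. Then (K1) holds. Choose $d$ such that the root $(m,n)$ takes the value $2m+n$ on it. This value is positive exactly for the roots with $m>0$, and (K2) holds.

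The root spaces with $m=1$ are orthogonal to $[\fn,\fn]$, on which $m\geq2$. The vector $\rho:=(1,0)$ satisfies $2(\rho|(1,n))=-2n$, which is the norm of $(1,n)$. So (K3) holds.

The roots separate the points of $\fh$. Hence Proposition~\ref{bounds} and Theorem~D apply with $\fg=\fa=\fm$. The monster acts on the groups by Lemma~\ref{symmetry}. These actions are faithful because the actions on the Lie algebras are.
\end{proof}

\begin{proof}[Proof of Theorem C]
We keep the notation from the proof of Theorem~A.

(a) Let $G$ be the closure of the subgroup in question, and put $\fl:=\{x\in E\colon\exp(\R x)\subseteq G\}$. Here $\exp x=\ve(x)$ for the constant path $x$. The set $\fl$ is closed in $E$. It is stable under scalars and under $G$.

Let $\beta_1,\beta_2\in\cP$ take values in $\fl$. Let $\eta_\nu$ be the curve which on $[\frac l\nu,\frac{l+1}\nu]$ is given by
\[
\eta_\nu\big(\tfrac{l+t}\nu\big):=\big(\beta_1(\tfrac l\nu)\star\beta_2(\tfrac l\nu)\big)(t),\qquad 0\leq t\leq1.
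\]
It is continuous, and $\ve(\eta_\nu)$ is a product of exponentials of elements of $\fl$. The sequence $(\eta_\nu)$ satisfies the hypotheses of Lemma~\ref{weak} with $\eta=\beta_1+\beta_2$. Hence $\ve(\beta_1+\beta_2)\in G$.

Taking constant paths, we see that $\fl$ is a vector space. For $x,y\in\fl$, differentiating the curve $\exp(tx)y$ in $\fl$ gives $[x,y]\in\fl$. Thus $\fl$ is a closed subalgebra which contains generators of $\fk$, and so $\fl=E$. Taking $\beta_1$ arbitrary and $\beta_2=0$ now gives $G=K^\infty$.

(b) Let $M_i\subseteq\fa$ be the sum of the root spaces for the roots in $-\alpha_{n+i}+\sum_{j\leq n}\Z\alpha_j$. This is a $\fg$-module generated by the highest weight vector $f_{n+i}$. Its highest weight $\Lambda_i:=-\alpha_{n+i}|_\fh$ satisfies $\Lambda_i(\alpha_j^\vee)=\delta_{ij}$. The inner product on $M_i$ is contravariant and positive definite, so $M_i\cong L(\Lambda_i)$.

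For $v\in M_i$ and $f=0$, the solutions of \eqref{galerkin} stay in $M_i$. Their norm is constant, by \eqref{contra}. Hence $K^\infty$ preserves the closure of $M_i$ in $V$ and acts on it smoothly by isometries. The derived action extends that of $\fk$. By density, we obtain a strongly continuous unitary representation on the Hilbert space completion.

(c) Apply Lemma~\ref{symmetry} to the complex conjugation of $\fa$ with respect to its split real form, which sends $D$ to $-D$. This conjugation commutes with the projections $Q_N$. So its fixed points in $\fk$ are dense among its fixed points in $E$ and in $E^\omega$.
\end{proof}

\end{document}
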